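\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbO}{\mathbb{O}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbV}{\mathbb{V}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
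\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}

\title{Wildly ramified affine Springer fibers in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider Witt-vector affine Springer fibers of classical groups, with no tameness assumption on the conjugacy class. We prove that each of them has the same integral $\ell$-adic homology as an explicitly constructed complex affine Springer fiber. This holds for $\GL_n$ in every residue characteristic, and for unitary, orthogonal and symplectic groups in every odd residue characteristic. The proof combines an equisingular lift of the conjugacy class with a criterion for the absence of vanishing cycles on graded classical Lie algebras.
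\end{abstract}
\maketitle

\section{Introduction}
Affine Springer fibers, introduced by Kazhdan and Lusztig \cite{KL}, are the spaces whose point counts are orbital integrals. Most results on their cohomology are proved over a field of Laurent series, often $\bbC((t))$. The main tools there, such as loop rotation and the Hitchin fibration, are not available over a $p$-adic field. The Witt-vector affine flag varieties of \cite{Zhu,BS} nevertheless allow one to define affine Springer fibers for $p$-adic groups \cite{Chi1}. For tame equi-valued conjugacy classes, Chi \cite{Chi2} showed that they have the same kind of paving as the one found by Goresky, Kottwitz and MacPherson \cite{GKM} in equal characteristic. This raises the question whether mixed characteristic produces any new cohomology at all.

The known comparisons do not reach a wildly ramified class over a given $p$-adic field. The transfer theorems of \cite{Wal,CHL} concern point counts and assume that $p$ is large, so that all maximal tori are tame. The affine Springer theory of \cite{NV} also assumes that $p$ is large. Bartling and Ito \cite{BI} allow every $p$, but they start from an element in equal characteristic and need the $p$-adic field to be sufficiently ramified in terms of that element. A wild class has no evident counterpart over another field, since its centralizer is described by a wild Galois action and $\bbC((t))$ has no wild extensions. Such classes occur in $\GL_n$ for every $p\le n$.

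In this paper we answer the question for classical groups. Let $G$ be a general linear group, or a unitary, orthogonal or symplectic group with $p\ne2$, and let $\ga$ be any regular semisimple element of its Lie algebra. We construct an element $\ga_\bbC$ for the corresponding group over $\bbC((t))$ such that
\[H_*(\Fl_\ga,\bbZ_\ell)\cong H_*(\Fl_{\ga_\bbC}(\bbC),\bbZ)\otimes\bbZ_\ell\qquad\text{for all }\ell\ne p.\]
Here $\Fl_\ga$ is the affine Springer fiber for any parahoric subgroup and any Moy-Prasad lattice, and the cohomology rings are isomorphic as well. This is our main result, Theorem \ref{thm:main} (see Remark \ref{rem:even} for one special case). In particular the Betti numbers of $\Fl_\ga$ are independent of $\ell$. We also show that purity of $\Fl_\ga$ is equivalent to purity of an affine Springer fiber over $\overline{\bbF}_p((t))$, see Corollary \ref{cor:purity}. The element $\ga_\bbC$ usually has different root valuations from $\ga$, and it cannot be found by writing $t$ for the uniformizer in a Puiseux expansion (Example \ref{exa:dyadic}). The hypothesis $p\ne2$ is needed already for $\Sp_4$ (Remark \ref{rem:two}). We do not treat exceptional groups.

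The proof has two parts. First we lift $\ga$ to the ring $W(\overline{\bbF}_p)((t))$ without changing its successive Newton polygons. This is in the spirit of MacLane's key polynomials \cite{Mac} and of Campillo's complex model of a plane branch in characteristic $p$ \cite{Cam}. Using Bando's affine Grassmannian \cite{Ban}, the lift gives families that join $\Fl_\ga$ to $\Fl_{\ga_\bbC}$. Then we show that these singular families have no vanishing cohomology, by descending induction on the Moy-Prasad depth. The induction is a sheaf-theoretic version of the descent in DeBacker's homogeneity theorem \cite{DeB}. That descent was applied to orbital integrals of tame elements in \cite{Tsai}; see also \cite{KT} for tame elements of $\GL_n$, and \cite{Chen} for equisingular families over $\bbC$. At the depth of a tame element one subtracts its leading term and passes to a twisted Levi subgroup. We instead make a monomial change in the pair formed by the uniformizer and $\ga$, so that a new operator takes the role of the uniformizer. This step does not distinguish between tame and wild depths.

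In \S\ref{sec:graded} we prove the required finite-dimensional results on vanishing cycles. In \S\ref{sec:lattice} we review lattice functions and introduce two families of local fields. The lift is constructed in \S\ref{sec:lift}, and the main theorem and its consequences are proved in \S\ref{sec:main}.

\section{Vanishing cycles on graded classical Lie algebras}\label{sec:graded}
The goal of this section is Proposition \ref{prop:criterion}, which relates the vanishing cycles of an equivariant complex to those of its spiral restrictions.

\subsection{The setup}\label{subsec:setup}
Throughout the paper $k=\overline{\bbF}_p$, $W=W(k)$ and $\ell\ne p$ is a prime. We write $[c]$ for Teichm\"uller representatives, and we identify an algebraic closure of $W[1/p]$ with $\bbC$. Tate twists are omitted. We treat two cases together, the \emph{linear} case and the \emph{self-dual} case. In the self-dual case we assume $p\ne2$ and fix three signs $\eps,\eps_u,\eps_v$.

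\begin{defn}
A \emph{graded space of rank $m$} over a $W$-algebra $R$ is a graded $R$-module $M=\bigoplus_{s\in\bbR}M_s$ with an automorphism $u$ of degree $1$, such that $\bigoplus_{0\le s<1}M_s$ is projective of rank $m$. In the self-dual case it also carries perfect pairings $M_s\times M_{-s}\to R$ with $\langle y,x\rangle=\eps\langle x,y\rangle$, for which the adjoint of $u$ is $u^*=\eps_uu$. A graded space over $W$ is called a \emph{type}.
\end{defn}

Let $M$ be a type and let $\sG=\sG_M$ be its automorphism group scheme. It is a product of general linear groups and, in the self-dual case, of the isometry groups of the symmetric or alternating forms $\langle x,y\rangle$ on $M_0$ and $\langle x,u^{-1}y\rangle$ on $M_{1/2}$. So $\sG$ is smooth and $\sG^\circ$ is split reductive. A graded space whose pieces have constant rank is \'etale locally the base change of a type, which is determined by these ranks.

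For $r\in\bbR$ let $\End_r$ be the space of endomorphisms of $M$ of degree $r$ that commute with $u$. We put $\sV=\sV_{M,r}\coloneqq\End_r$ in the linear case, and
\[\sV=\sV_{M,r}\coloneqq\{\xi\in\End_r\mid\xi^*=\eps_v\xi\}\]
in the self-dual case. The group $\sG$ acts on $\sV$ by conjugation. Let $\cN\subset\sV$ be the closed subset of nilpotent endomorphisms. If $r=d/e$ in lowest terms with $e>0$, let
\begin{equation}\label{eq:chi}
\chi\colon\sV\to\bbA^m
\end{equation}
send $\xi$ to the coefficients of the characteristic polynomial of $\xi^eu^{-d}$ on $\bigoplus_{0\le s<1}M_s$. Its components are invariant and homogeneous of positive degree, and $\cN=\chi^{-1}(0)$.

For a cocharacter $\mu$ of $\sG$ we denote weight spaces by superscripts, as in $M^b$, $\sV^b$ and $\sV^{\ge b}$. We write $\sG^\mu$ for the centralizer of $\mu$ and $\sU_\mu$ for the unipotent subgroup on which $\mu$ has positive weights.

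\subsection{Nilpotent elements}
The following form of the Jacobson-Morozov theorem needs no lower bound on $p$.

\begin{lem}\label{lem:JM}
Let $\kappa$ be an algebraically closed field over $W$. For each $N\in\cN(\kappa)$ there is a cocharacter $\la$ of $\sG_\kappa$ such that $N\in\sV^2$, the $\sU_\la$-orbit of $N$ is $N+\sV^{>2}$, and the stabilizer of $N$ in $\sU_\la$ is connected. Moreover, $\sG(\kappa)$ has finitely many orbits on $\cN(\kappa)$.
\end{lem}
\begin{proof}
Choose a homogeneous Jordan basis for $N$ over the graded field $\kappa[u^{\pm1}]$. Give a chain $x,Nx,\dots,N^{j-1}x$ the weights $1-j,3-j,\dots,j-1$. Then $N$ has weight $2$ and
\[M^{\ge b}=\sum_{i\ge\max(0,-b)}\im N^{b+i}\cap\ker N^{i+1}.\]
So this filtration is preserved by every endomorphism that commutes with $N$. Consider its splittings by $u$-stable graded subspaces for which $N$ has weight $2$. They form a torsor under the unipotent group of all $1+x$, where $x\in\End_0^{>0}$ commutes with $N$.

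In the linear case let $\la$ be any such splitting. In the self-dual case the filtration is self-dual because $N^*=\pm N$. Hence the involution $\theta(g)=(g^*)^{-1}$ acts on the torsor and on the unipotent group. If $\theta(\la_0)=g\cdot\la_0$, then $\theta(g)=g^{-1}$. Since $p\ne2$, the element $g$ has a unique unipotent square root, and $\la\coloneqq g^{1/2}\cdot\la_0$ is fixed by $\theta$. In both cases $\la$ is a cocharacter of $\sG_\kappa$.

An endomorphism commuting with $N$ has no component of negative weight. So $\ad N$ is injective on $\End_{-r}^{-j-2}$ for $j\ge0$. By duality under the trace form, $\ad N\colon\End_0^j\to\End_r^{j+2}$ is surjective for $j\ge0$. In the self-dual case we have $[x,N]^*=-\eps_v[x^*,N]$. Taking eigenspaces of $*$, we get in both cases
\[[\mathrm{Lie}(\sG)^j,N]=\sV^{j+2},\qquad j\ge0.\]
Thus the $\sU_\la$-orbit of $N$ is open in $N+\sV^{>2}$. It is also closed, as an orbit of a unipotent group on an affine variety. The stabilizer is contracted to the identity by $\la$, so it is connected. Finally, $N$ lies in the unique open $\sG^\la$-orbit on $\sV^2$. The weights of $\la$ on $M$ are less than $m$ in absolute value, so there are finitely many possible $\la$ up to conjugacy. Hence there are finitely many orbits.
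\end{proof}

\subsection{Acyclic systems}
Let $S$ be the spectrum of a strictly henselian discrete valuation ring over $W$ with residue field $k$. We also allow the perfection of such a scheme in characteristic $p$. In that case all schemes below are perfections of schemes of finite type, which makes no difference for \'etale sheaves.

Let $Y$ be of finite type over $S$ and let $K\in D^b_c(Y,\bbZ_\ell)$. We write $K_k$ for the restriction of $K$ to the special fiber, $\Psi K$ for the nearby cycles, and $\Phi K$ for the cone of $K_k\to\Psi K$. Since affine Springer fibers need not be of finite type, we work with projective systems.

\begin{defn}
A \emph{system} on $Y$ is a projective system $K=(K_j)_{j\ge1}$ in $D^b_c(Y,\bbZ_\ell)$ that is bounded below uniformly in $j$. It is \emph{null} if for all $i,j$ there is $j'\ge j$ such that $\cH^i(K_{j'})\to\cH^i(K_j)$ is zero. It is \emph{acyclic} if $\Phi K$ is null.
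\end{defn}

Acyclicity passes to direct summands, is preserved by proper push-forward, and can be checked on a smooth cover. So it makes sense for equivariant systems, by which we mean systems on a quotient stack. The external product over $S$ of two acyclic systems is acyclic. Indeed, the K\"unneth formula $\Psi(K\boxtimes K')\cong\Psi K\boxtimes\Psi K'$ of \cite[Th\'eor\`eme 4.7]{Ill} shows that $\Phi(K\boxtimes K')$ is an extension of $\Phi K\boxtimes\Psi K'$ by $K_k\boxtimes\Phi K'$. Both are null, because of the uniform lower bounds.

Let $Y_1\subset Y_2\subset\cdots$ be closed embeddings of separated $S$-schemes of finite type, with structure maps $h_j$. We call $(Y_j)$ \emph{acyclic} if the system $(Rh_{j!}\bbZ_\ell)$ on $S$ is acyclic.

\begin{lem}\label{lem:torsor}
Let $Y_j'\to Y_j$ be compatible torsors under a split connected reductive group $\sH$. If $(Y_j')$ is acyclic, then so is $(Y_j)$.
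\end{lem}
\begin{proof}
Let $\sB\subset\sH$ be a Borel subgroup and factor the torsor through $Y_j'/\sB$. For each of the two resulting maps $q$, the sheaves $R^bq_!\mathbb{Z}_\ell$ are constant, with values in free modules $H^b$ that are not all zero. So it suffices to treat a map $Y'_j\to Y_j$ with this property. Write $\Phi^a(Y)$ for the pro-module $(H^a\Phi(Rh_{j!}\bbZ_\ell))_j$. There is a spectral sequence of pro-modules
\[\Phi^a(Y)\otimes H^b\Longrightarrow\Phi^{a+b}(Y').\]
If some $\Phi^a(Y)$ is nonzero, take $a$ and $b$ minimal with $\Phi^a(Y)\ne0$ and $H^b\ne0$. This corner term survives, so $(Y_j')$ is not acyclic.
\end{proof}

\subsection{Spiral restriction}
We now view $\sG$ and $\sV$ over $S$. For a cocharacter $\mu$ of $\sG$ and $\rho\in\bbZ$, let $\mathrm{pr}\colon\sV^{\ge\rho}\to\sV^\rho$ be the projection and put
\[\Res_{\mu,\rho}K\coloneqq R\,\mathrm{pr}_!(K|_{\sV^{\ge\rho}}).\]
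This is the spiral restriction of Lusztig and Yun \cite{LY}. It is the hyperbolic localization for the action $\tau\mapsto\tau^{-\rho}\mu(\tau)$ of $\bbG_m$ on $\sV$, compare \cite[\S5]{LTVX}. It does not change if $(\mu,\rho)$ is multiplied by a positive integer. We use the following theorem of Richarz \cite[Corollary to Theorem B]{Ric}. For a linear $\bbG_m$-action over $S$ and torsion coefficients, the natural map exchanging hyperbolic localization and $\Psi$ is an isomorphism on every complex whose generic fiber is an iterated cone of $\bbG_m$-equivariant complexes.

\begin{lem}\label{lem:commute}
Let $K$ be a $\sG$-equivariant complex on $\sV$. Suppose that $K$ is supported on $\cN$, or that it is equivariant for $\sG\times\bbG_m$, where $\bbG_m$ acts by a nonzero power of the scaling action.
\begin{enumerate}
\item We have $\Res_{\mu,\rho}\Phi K\cong\Phi\Res_{\mu,\rho}K$ for all $(\mu,\rho)$.
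\item Let $N\in\cN(k)$ and lift the cocharacter $\la$ of Lemma \ref{lem:JM} to $W$. Then, functorially in $K$,
\[\cH^i(\Phi K)_N\cong\cH^{i+2\dim\sV^{>2}}(\Phi\Res_{\la,2}K)_N.\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) We may check this modulo $\ell$ and after a finite extension of $S$. In the second case Richarz's theorem applies to a multiple of $(\mu,\rho)$. In the first case there are finitely many nilpotent orbits. So the geometric generic fiber of $K$ is an iterated cone of shifts of equivariant local systems on orbits, extended by zero. Let $\tau\in\bbG_m$ act on $\sV$ by $\tau^2$. The stabilizer of a nilpotent $N$ in $\sG\times\bbG_m$ is the semi-direct product of its stabilizer in $\sG$ with the torus $\{(\la(\tau),\tau^{-1})\}$. The two stabilizers have the same component group. Hence these local systems are $\sG\times\bbG_m$-equivariant, and the theorem applies again.

(2) By Lemma \ref{lem:JM}, the equivariant sheaves $\cH^i(\Phi K)$ are constant on the affine space $\mathrm{pr}^{-1}(N)=N+\sV^{>2}$. Now apply (1).
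\end{proof}

\begin{prop}\label{prop:criterion}
Let $K$ be a $\sG$-equivariant system on $\sV$.
\begin{enumerate}
\item Suppose that $K$ is supported on $\cN$. If $\Res_{\la,2}K$ is acyclic for all $\la$, then $K$ is acyclic.
\item Suppose that $K$ is supported on $\cN$, or that $r\in\bbQ$ and $K$ is supported on $\chi^{-1}(w)$ for some $w\in W^m$ that is nonzero modulo $p$. If $K$ is acyclic, then $\Res_{\mu,\rho}K$ is acyclic for all $\mu$ and all $\rho\ne0$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Lemma \ref{lem:commute}(2) the stalk of $\Phi K$ at each $N\in\cN(k)$ is null. There are finitely many orbits, so $\Phi K$ is null.

(2) The functor $\Res_{\mu,\rho}$ has finite cohomological amplitude, so it preserves null systems. If $K$ is supported on $\cN$, the claim therefore follows from Lemma \ref{lem:commute}(1).

Suppose that $K$ is supported on $Z=\chi^{-1}(w)$. Define $A\colon\bbG_m\times\sV\to\sV$ by $A(\tau,\xi)=\tau^{|\rho|}\xi$, and put $K'\coloneqq RA_!(\bbZ_\ell\boxtimes K)$. Lemma \ref{lem:commute} applies to $K'$. We claim that $K'$ is acyclic.

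Let $e_1,\dots,e_m$ be the degrees of the components of $\chi$. The map $\bbA^1\to\bbA^m$ given by $\tau\mapsto(\tau^{|\rho|e_i}w_i)_i$ is finite, because some $w_i$ is a unit. It restricts to a finite map $\bbG_m\to\bbA^m\setminus\{0\}$, whose base change along $\chi$ is
\[A\colon\bbG_m\times Z\to\sV\setminus\cN.\]
Hence $K'$ is acyclic on $\sV\setminus\cN$. On the other hand $K'$ vanishes on $\cN$, and $\sV^{\ge2}\subset\cN$ for every cocharacter $\la$. So $\Res_{\la,2}K'=0$, and Lemma \ref{lem:commute}(2) shows that $\Phi K'$ vanishes on $\cN$. This proves the claim.

By Lemma \ref{lem:commute}(1), the system $\Res_{\mu,\rho}K'$ is acyclic. By base change it equals $RA_!(\bbZ_\ell\boxtimes\Res_{\mu,\rho}K)$. On $\sV^\rho$ the scalar $\tau^{|\rho|}$ acts as $\mu(\tau)^{\pm1}$, and $\Res_{\mu,\rho}K$ is equivariant for $\mu$. Therefore
\[\Res_{\mu,\rho}K'\cong\Res_{\mu,\rho}K[-1]\oplus\Res_{\mu,\rho}K[-2],\]
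and $\Res_{\mu,\rho}K$ is acyclic.
\end{proof}

\section{Review on lattice functions and families of local fields}\label{sec:lattice}
\subsection{Classical groups over local fields}\label{subsec:classical}
By a local field we mean a complete discretely valued field $F$ with residue field $k$, or the field $\bbC((t))$. Let $\cO$ be its valuation ring, which is a $W$-algebra. Let $\varpi$ be a uniformizer, with $\val(\varpi)=1$, and let $V$ be a finite dimensional $F$-vector space.

In the linear case we put $G=\GL(V)$. In the self-dual case $F$ carries a $W$-linear involution $\sigma$, possibly trivial, and we choose $\varpi$ with $\sigma(\varpi)=\pm\varpi$. The space $V$ carries a non-degenerate form, linear in the second variable, with $\langle y,x\rangle=\eps\,\sigma\langle x,y\rangle$. Then $G$ is its full isometry group, a unitary, orthogonal or symplectic group over $F^\sigma$. In all cases $\fg\subset\End_F(V)$ denotes the rational points of the Lie algebra of $G$. Every classical group of this kind over a $p$-adic field becomes one of these over the completed maximal unramified extension.

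\subsection{Lattice functions and affine Springer fibers}\label{subsec:ASF}
A \emph{lattice function} on $V$ is a decreasing left-continuous family $L=(L_s)_{s\in\bbR}$ of $\cO$-lattices with $\varpi L_s=L_{s+1}$. Put $L_{s+}\coloneqq\bigcup_{s'>s}L_{s'}$ and $\gr_sL\coloneqq L_s/L_{s+}$. In the self-dual case we require
\begin{equation}\label{eq:self-dual}
L_{(-s)+}=L_s^\vee\coloneqq\{x\in V\mid\langle x,L_s\rangle\subset\varpi\cO\}.
\end{equation}
Then $\gr L$ is a graded space over the residue field, with $u=\varpi$. Its type is called the type of $L$.

The points $y$ of the extended Bruhat-Tits building of $G$ are the lattice functions $L$, and the Moy-Prasad filtration is
\[\fg_{y,r}=\{x\in\fg\mid xL_s\subset L_{s+r}\text{ for all }s\},\]
see \cite{BL,BrS,Lem}. Let $M$ be the type of $y$. The stabilizer of $y$ surjects onto $\sG_M$, and the parahoric subgroup is the inverse image of $\sG_M^\circ$. Lattice functions of the same type are conjugate. Let $\cG_y$ be the parahoric group scheme. For $\ga\in\fg$ and $r\in\bbR$, the generalized affine Springer fiber of \cite{GKM,Chi2} is
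\[\Fl_{M,\ga,r}\coloneqq\{g\in LG/L^+\cG_y\mid\Ad(g)^{-1}\ga\in\fg_{y,r}\}.\]
We use Witt-vector loop groups in mixed characteristic, and we put $\Fl_{M,\ga,r}=\emptyset$ if no lattice function has type $M$. The usual affine Springer fibers are those with $r=0$. In the orthogonal case $\Fl_{M,\ga,r}$ is the disjoint union of two fibers for $\mathrm{SO}(V)$.

By the description above, $\Fl_{M,\ga,r}$ parametrizes, up to universal homeomorphism, the lattice functions $L$ with $\ga L_s\subset L_{s+r}$ together with a $\sG_M^\circ$-orbit of isomorphisms $M\cong\gr L$. It is an increasing union of (perfections of) projective varieties. Its homology is the colimit of their homology, and its cohomology is the limit of their cohomology.

\subsection{Two families of local fields}\label{subsec:families}
We use two functors $R\mapsto\cO(R)$ with values in $W[[t]]$-algebras.
\begin{itemize}
\item[(I)] Let $F$ be of mixed characteristic. The base is the perfection of $\bbA^1=\Spec k[a]$, the test rings $R$ are the perfect $k[a]$-algebras, and
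\[\cO(R)\coloneqq(W(R)\otimes_W\cO)[[t]]/(\varpi-[a]t).\]
The fiber at $a=1$ is $\cO$, with $t=\varpi$. The fiber at $a=0$ is $k[[t]]$.
\item[(II)] The base is $\Spec W$, the test rings are the reduced $W$-algebras, and $\cO(R)\coloneqq R[[t]]$. The geometric fibers are $k[[t]]$ and $\bbC[[t]]$.
\end{itemize}
In both families $\cO(R)$ is $t$-adically complete, $t$ is not a zero divisor, and $\cO(R)/t=R$. In the self-dual case $\sigma$ acts on $W[[t]]$ and on $\cO(R)$, with $\sigma(t)/t=\sigma(\varpi)/\varpi$.

Let $\bbV$ be a finite free module over $W((t))=W[[t]][1/t]$ and put $\bbV(R)\coloneqq\bbV\otimes_{W[[t]]}\cO(R)$. A \emph{lattice} is a finite projective $\cO(R)$-submodule $L\subset\bbV(R)$ with $L[1/t]=\bbV(R)$.

\begin{lem}\label{lem:between}
Let $L'\subset L$ be lattices with $tL\subset L'$. Then $L/L'$ is a finite projective $R$-module, and the lattices between $L'$ and $L$ correspond to the direct summands of $L/L'$.
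\end{lem}
\begin{proof}
The $R$-modules $L/L'$ and $L'/tL$ are finitely presented, and their fiber dimensions add up to the rank of $\bbV$. By semi-continuity these dimensions are locally constant. Since $R$ is reduced, both modules are projective. The same argument shows that an intermediate lattice gives a direct summand. Conversely, a finite projective $R$-module has projective dimension at most $1$ over $\cO(R)$. So the kernel of a surjection from $L$ onto it is a lattice.
\end{proof}

The functor of lattices is an increasing union of proper schemes over the base, up to perfection in case (I). This is classical in case (II). In case (I) it is due to Bando \cite[\S3]{Ban}; see also \cite[Proposition 2.2]{BC} for the representability. Properness can be seen from Lemma \ref{lem:between}, which shows that each bounded part is covered by the images of finitely many towers of projective bundles. The inclusion of one lattice in another is a closed condition.

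\section{Equisingular lifting of conjugacy classes}\label{sec:lift}
From now on $F$ has residue field $k$, and $\ga\in\fg$ has squarefree characteristic polynomial on $V$. Then $E\coloneqq F[\ga]$ is a product of fields $E_i$, and we identify $V$ with $E$. Let $\ord_i$ be the normalized valuation of $E_i$. For a set $I$ of indices we put $E_I\coloneqq\prod_{i\in I}E_i$.

\subsection{The Newton tree}\label{subsec:tree}
We define a rooted tree whose nodes are triples $(I,u,v)$ with $u,v\in E_I$ and $0<\ord_i(u)<\infty$ for $i\in I$. The root is the set of all indices, with $u=\varpi$ and $v=\ga$. The \emph{rank} of a node is $m\coloneqq\sum_{i\in I}\ord_i(u)$. The nodes of rank $1$ are the leaves.

Consider a node of rank $m>1$. We show below that $v\ne0$. Its \emph{slope} is
\[r_0\coloneqq\min_{i\in I}\frac{\ord_i(v)}{\ord_i(u)}=\frac de,\qquad\gcd(d,e)=1,\quad1\le e\le m.\]
Put $z\coloneqq v^eu^{-d}$, which is integral. For $c\in k$ let $I_c$ be the set of $i\in I$ at which $z$ has residue $c$. Let $\alpha,\beta$ be the integers with $\alpha e+\beta d=1$ and $0\le\beta<e$. There is one child for each nonempty $I_c$. For $c=0$ it is $(I_0,u,v)$. For $c\ne0$ it is $(I_c,u',v')$, where
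\begin{equation}\label{eq:down}
u'\coloneqq u^\alpha v^\beta,\qquad v'\coloneqq z-[c].
\end{equation}
We have $\ord_i(u')=\ord_i(u)/e$ and $\ord_i(v')>0$ for $i\in I_c$. On $E_{I_c}$ the inverse substitution is
\begin{equation}\label{eq:up}
u=(u')^e([c]+v')^{-\beta},\qquad v=(u')^d([c]+v')^{\alpha}.
\end{equation}
No $e$-th root is extracted here, so $p$ may divide $e$. At least one child has $c\ne0$.

A node is \emph{original} if it is reached from the root by steps with $c=0$ only. At such a node $u=\varpi$ and $v=\ga$. At any other node $u$ and $v$ are topologically nilpotent, so $d\ge1$. Composing the substitutions \eqref{eq:up}, we get at such a node
\begin{equation}\label{eq:varpi}
\varpi=u^{h}\phi(u,v),\quad\ga=\psi(u,v),\qquad h\ge1,\quad\phi\in W[[u,v]]^\times,\quad\psi\in W[[u,v]][1/u].
\end{equation}

\begin{lem}\label{lem:finite}
At every node of rank $m>1$ we have $v\ne0$, and the tree is finite.
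\end{lem}
\begin{proof}
If $v=0$ at an original node, then $E_I=F$ and $m=1$. At any other node, let $D$ be the image of $W[[u]]$ in $E_I$. We claim that $v\in D$ implies $m=1$. Indeed, \eqref{eq:varpi} then gives $\varpi\in uD$. Hence $D$ contains $\cO$, and $p\in uD$. So the maximal ideal of the noetherian local ring $D$ is generated by the non-nilpotent element $u$, and $D$ is a discrete valuation ring. Its fraction field contains $F$ and $\ga$, so it equals $E_I$. This proves the claim, and with it the first assertion.

If the tree were infinite, it would contain an infinite path. The rank does not increase along the path, so it is eventually constant. From then on every step has $c\ne0$, $I_c=I$ and $e=1$. After one such step the nodes are not original, and \eqref{eq:up} reads $u=u'$ and $v=u^d([c]+v')$ with $d\ge1$. Iterating this, we express $v$ as a power series in $u$ over $W$. By the claim the node is a leaf, a contradiction.
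\end{proof}

\subsection{Construction of the lift}\label{subsec:lift}
Each index $i$ belongs to exactly one leaf. There $u$ is a uniformizer of $E_i$, and $v$ has a unique expansion $v=\sum_j[c_j]u^j$. We introduce variables $\pi_i$ and put
\[\bbO\coloneqq\prod_iW[[\pi_i]],\qquad\bbE\coloneqq\prod_iW((\pi_i)),\qquad\bbE_I\coloneqq\prod_{i\in I}W((\pi_i)).\]
At the leaf of $i$ we define $\tilde u\coloneqq\pi_i$ and $\tilde v\coloneqq\sum_j[c_j]\pi_i^j$. Going up the tree, we define $\tilde u,\tilde v\in\bbE_I$ at every node. On $I_0$ they are those of the child, and on $I_c$ with $c\ne0$ they are given by \eqref{eq:up}. By induction their $i$-th components satisfy
\begin{equation}\label{eq:orders}
\tilde u\in\pi_i^{\ord_i(u)}W[[\pi_i]]^\times,\qquad\tilde v\in\pi_i^{\ord_i(v)}W[[\pi_i]]^\times,
\end{equation}
where $\pi_i^\infty=0$. The identities \eqref{eq:down}, \eqref{eq:up} and \eqref{eq:varpi} hold for the lifted elements. The element $\tilde z=\tilde v^e\tilde u^{-d}$ is congruent to $[c]$ modulo $\pi_i$ for $i\in I_c$.

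Let $t$ and $\tilde\ga$ be the elements $\tilde u$ and $\tilde v$ at the root. By \eqref{eq:orders} and Weierstrass division, $W[[\pi_i]]$ is free over $W[[t]]$ with basis $1,\pi_i,\dots,\pi_i^{n_i-1}$, where $n_i=[E_i:F]$. So $\tilde\ga$ is an endomorphism of the finite free $W((t))$-module $\bbV\coloneqq\bbE$. We call it the \emph{equisingular lift} of $\ga$.

\begin{prop}\label{prop:lift}
\leavevmode
\begin{enumerate}
\item The specialization of $(\bbV,\tilde\ga)$ along $t\mapsto\varpi$ is $(V,\ga)$.
\item Let $\cO'$ be a complete discrete valuation ring over $W[[t]]$ with uniformizer $t$, and let $F'$ be its fraction field. Then $W[[\pi_i]]\otimes_{W[[t]]}\cO'$ is a discrete valuation ring with uniformizer $\pi_i$. The specialization $\ga'$ of $\tilde\ga$ to $F'$ has squarefree characteristic polynomial, with irreducible factors of degrees $n_i$.
\item In the self-dual case the form on $V$ lifts to a perfect form of the same kind on $\bbV$, for which $\tilde\ga^*=-\tilde\ga$. There is an involution of the tree such that the adjoint takes the elements $\tilde u,\tilde v$ of a node to those of its image, up to signs. The dual of a lattice $\prod_i\pi_i^{j_i}W[[\pi_i]]$ is again of this form.
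\end{enumerate}
\end{prop}
\begin{proof}
(1) Send $\pi_i$ to the uniformizer $u$ at its leaf. This takes each $\tilde u,\tilde v$ to $u,v$. It induces a surjection from $W[[\pi_i]]\otimes_{W[[t]]}\cO$ onto the valuation ring of $E_i$. Both are free $\cO$-modules of rank $n_i$, so this is an isomorphism.

(2) The ring is finite and free over $\cO'$. In it $t$ is a unit times $\pi_i^{n_i}$, and the quotient by $\pi_i$ is the field $\cO'/t$. This gives the first assertion. Going down the tree, we see that $F'[\ga']$ contains the idempotent of each node and the specializations of its $\tilde u,\tilde v$. Here we use \eqref{eq:down}, and the fact that the $[c]$ have distinct residues, so that the idempotent of $I_c$ is a limit of polynomials in $\tilde z$. Thus $F'[\ga']$ contains every $\pi_i$ and equals $\bbE\otimes_{W((t))}F'$.

(3) The adjoint extends $\sigma$ to an involution of $E$ with $\sigma(\ga)=-\ga$. It permutes the indices $i$. Since $p\ne2$, we have $[-c]=-[c]$. So by induction $\sigma$ permutes the nodes, taking $u$ and $v$ to the corresponding elements up to signs. At the leaves, this defines a $W$-linear involution $\sigma$ of $\bbE$ by $\pi_i\mapsto\pm\pi_{\sigma i}$, with the same signs as in $E$. By the uniqueness of the expansions at the leaves and by \eqref{eq:up}, it acts on all $\tilde u,\tilde v$ with the same signs as on $u,v$.

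The form on $V=E$ is $\langle x,y\rangle=\omega(\sigma(x)y)$, where $\omega$ is a generator of the $E$-module $\Hom_F(E,F)$ with $\sigma\omega\sigma=\eps\omega$. The $\bbO$-module $\Omega\coloneqq\Hom_{W[[t]]}(\bbO,W[[t]])$ is free of rank one, because each $W[[\pi_i]]$ is monogenic over $W[[t]]$. Choose integers $j_i$ such that $\omega$ generates the specialization of $J\coloneqq(\pi_i^{j_i})_i\,\Omega$. Then $J$ is stable under conjugation by $\sigma$. Lift $\omega$ to $\omega_1\in J$ and put $\tilde\omega\coloneqq\frac12(\omega_1+\eps\,\sigma\omega_1\sigma)$. This still lifts $\omega$, so it generates $J$ by Nakayama's lemma. The form $\tilde\omega(\sigma(x)y)$ has all the required properties.
\end{proof}

\section{Comparison of affine Springer fibers}\label{sec:main}
\subsection{Statement of the main result}
We keep the notation of \S\ref{sec:lift}. Let $\ga_k$ and $\ga_\bbC$ be the specializations of $\tilde\ga$ to $k((t))$ and $\bbC((t))$. By Proposition \ref{prop:lift} they lie in classical Lie algebras of the same kind as $\fg$, and $\ga_\bbC$ is regular semisimple. The characteristic polynomial of $\ga_k$ is squarefree, but it may be inseparable.

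\begin{thm}\label{thm:main}
Let $F$ be a local field with residue field $k=\overline{\bbF}_p$. Let $G$ be a classical group as in \S\ref{subsec:classical}, with $p\ne2$ unless $G=\GL(V)$. Let $\ga\in\fg$ have squarefree characteristic polynomial. For every type $M$, every $r\in\bbR$ and every prime $\ell\ne p$, there are isomorphisms
\[H_*(\Fl_{M,\ga,r},\bbZ_\ell)\cong H_*(\Fl_{M,\ga_k,r},\bbZ_\ell)\cong H_*(\Fl_{M,\ga_\bbC,r},\bbZ_\ell),\]
and likewise for the cohomology rings. They commute with the automorphisms of $\bbV$ that preserve $\tilde\ga$ and the form. The same holds with $\ga$ replaced by the specialization of $\tilde\ga$ to any other local field with residue field $k$, equipped with a uniformizer and an involution of the same kind.
\end{thm}

These automorphisms include the usual lattice of translations. In the linear case it is generated by the $\pi_i$. In the self-dual case it is generated by the $\pi_i/\sigma(\pi_i)$, with one $i$ from each pair $\{i,\sigma i\}$ of distinct indices. Here $\pi_i$ is extended by $1$ on the other factors.

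We prove Theorem \ref{thm:main} by induction on the Newton tree. The proof ends in \S\ref{subsec:end}. Fix one of the families of \S\ref{subsec:families}. In case (I) let $S$ be the strict henselization of the base at $a=0$ or at $a=1$, and in case (II) let $S=\Spec W$. From now on we write $u,v,z$ for $\tilde u,\tilde v,\tilde z$.

\subsection{The spaces attached to a node}
Fix a node $(I,u,v)$ of rank $m$ and put $\bbV_I\coloneqq\bbE_I$. If $G$ is an isometry group and the node is fixed by $\sigma$, we treat the node as self-dual. Its signs are given by $u^*=\eps_uu$ and $v^*=\eps_vv$. All other nodes are treated as linear. A real number $r$ is \emph{admissible} if the node is original or $r\ge0$.

Let $M$ be a type of rank $m$ and let $r$ be admissible. Consider decreasing families $(L_s)_{s\in\bbR}$ of lattices in $\bbV_I(R)$ such that $L_s=L_{s'}$ whenever $M$ vanishes in all degrees in $[s,s')$, and
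\begin{equation}\label{eq:uv}
uL_s=L_{s+1},\qquad vL_s\subset L_{s+r}.
\end{equation}
At a self-dual node we also impose \eqref{eq:self-dual}, with $t\cO(R)$ in place of $\varpi\cO$.

Then $t$ kills $\gr L$. This is clear at an original node. At any other node $u$ and $v$ are topologically nilpotent and preserve $L_s$, so $tL_s=L_{s+h}$ by \eqref{eq:varpi}. By Lemma \ref{lem:between}, $\gr L$ is a graded space over $R$, with the automorphism induced by $u$. Let $X(M,r)$ be the space of these families for which $\gr L$ has type $M$. It is closed in a finite product of spaces of lattices, so it is an increasing union of proper $S$-schemes $X_j$.

Let $\wt X(M,r)\to X(M,r)$ be the $\sG_M$-torsor of \emph{frames}, that is, of isomorphisms $M\otimes_WR\cong\gr L$. The endomorphism $\bar v$ of $\gr L$ of degree $r$ induced by $v$ gives an equivariant map
\[f\colon\wt X(M,r)\to\sV_{M,r}.\]
Let $f_j$ be its restriction over $X_j$. We obtain an equivariant system on $\sV_{M,r}$,
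\[\cF(M,r)\coloneqq(Rf_{j!}\bbZ_\ell)_j.\]
As a pro-object it does not depend on the choice of the $X_j$.

\begin{prop}\label{prop:acyclic}
For every node, every type $M$ and every admissible $r$, the system $\cF(M,r)$ is acyclic.
\end{prop}

We prepare the proof in the next two subsections.

\subsection{Variation of the depth}
Let $\mu$ be a cocharacter of $\sG=\sG_M$ and let $\delta>0$. Define a type $M(\delta\mu)$ by moving the weight space $M_s^b$ to degree $s+\delta b$.

\begin{lem}\label{lem:wall}
Let $\rho\in\bbZ$ and let $\delta>0$ be sufficiently small. Put $M'=M(\delta\mu)$ and $r'=r+\delta\rho$, and suppose that $r$ and $r'$ are admissible. Then $\sG_{M'}=\sG^\mu$, $\sV_{M',r'}=\sV_{M,r}^\rho$, and
\[\Res_{\mu,\rho}\cF(M,r)\cong\cF(M',r')[-2\dim\sU_\mu].\]
\end{lem}
\begin{proof}
For small $\delta$, the degrees of $M'$ form separate clusters around the degrees of $M$. An endomorphism has degree $r'$ on $M'$ exactly when it has degree $r$ and weight $\rho$ on $M$, and similarly for degree $0$. This gives the first two assertions.

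Let $L'$ be a point of $X(M',r')$. Collapsing each cluster, we get a family $L$ of type $M$ and a $u$-stable filtration
\[\Fil^b\gr_sL\coloneqq L'_{s+\delta b}/L_{s+},\]
where $b$ runs over the weights of $\mu$. At a self-dual node, $L'$ is self-dual if and only if $L$ and the filtration are. The inclusions $vL'_{s+\delta b}\subset L'_{s+r+\delta(b+\rho)}$ are equivalent to
\[vL_s\subset L_{s+r}\quad\text{and}\quad\bar v\,\Fil^b\subset\Fil^{b+\rho}.\]
Conversely, by Lemma \ref{lem:between}, every such pair $(L,\Fil)$ with the ranks prescribed by $\mu$ comes from a unique $L'$. In particular $X(M',r')\to X(M,r)$ is proper, so we may exhaust $X(M',r')$ by the inverse images of the $X_j$.

It follows that $f^{-1}(\sV^{\ge\rho})$ parametrizes the points $L'$ together with a frame of $\gr L$ that takes $M^{\ge b}$ to $\Fil^b$. These frames form a torsor under $\sG^\mu\ltimes\sU_\mu$. Passing to the associated graded makes $f^{-1}(\sV^{\ge\rho})$ a $\sU_\mu$-torsor over $\wt X(M',r')$, compatibly with $\mathrm{pr}\colon\sV^{\ge\rho}\to\sV^\rho$. The formula follows by base change, since $\sU_\mu$ is an affine space.
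\end{proof}

Put $\Gamma\coloneqq\frac1{m!}\bbZ$. It contains the slope of the node if $m>1$.

\begin{lem}\label{lem:facet}
Let $M'$ be a type, let $r'\notin\Gamma$ be admissible, and let $r$ be the least element of $\Gamma$ greater than $r'$. Then there are a type $M$, a cocharacter $\mu$ of $\sG_M$ and an integer $\rho<0$ such that $\cF(M',r')$ is isomorphic to a shift of $\Res_{\mu,\rho}\cF(M,r)$.
\end{lem}
\begin{proof}
Choose a homogeneous basis $x_1,\dots,x_m$ of $M'$ over $W[u^{\pm1}]$, of degrees $y_1',\dots,y_m'$. At a self-dual node choose it so that $x_i$ pairs nontrivially only with a $u$-translate of $x_{i^*}$, for an involution $i\mapsto i^*$. Let $\cA=\bbR^m$ at a linear node. At a self-dual node let $\cA\subset\bbR^m$ be defined by $y_i+y_{i^*}=y'_i+y'_{i^*}$. For $y\in\cA$, giving $x_i$ the degree $y_i$ defines a type $M[y]$.

The hyperplanes $y_i-y_j\in\bbZ$ and $y_i-y_j\in q+\bbZ$, where $i=j$ is allowed, cut $\cA\times\bbR=\{(y,q)\}$ into facets. On a facet the relative order of the numbers in the sets $y_i+\bbZ$ and $y_j+q+\bbZ$ is constant. So the equivariant map $\wt X(M[y],q)\to\sV_{M[y],q}$ depends only on the facet, up to re-indexing the lattices.

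We claim that if $q\notin\Gamma$, then the last coordinate can be increased within the facet of $(y,q)$. Form a graph on $\{1,\dots,m\}$ with an edge of length $b\in\{0,1\}$ from $j$ to $i$ whenever $y_i-y_j\in bq+\bbZ$. A simple cycle has signed length $b$ with $|b|\le m$ and $bq\in\bbZ$, so $b=0$. Hence there is $\nu\in\bbR^m$ such that every edge from $j$ to $i$ has length $\nu_i-\nu_j$. At a self-dual node $(-\nu_{i^*})_i$ has the same property, and after averaging we may assume that $\nu_i+\nu_{i^*}=0$. A small step in the direction $(\nu,1)$ stays in the facet, which proves the claim.

The closure of the facet of $(y',r')$ is a union of facets. It is compact, modulo simultaneous translation of the $y_i$ at a linear node. By the claim, the maximum of the last coordinate on it lies in $\Gamma$, so it is at least $r$. Therefore the closure contains a point $(y,r)$. The directions leading from $(y,r)$ into the facet form a relatively open rational cone that contains $(y'-y,r'-r)$. Choose an integral point $(\mu,\rho)$ of this cone with $\rho<0$. Then $\mu$ is a cocharacter of $\sG_{M[y]}$, and Lemma \ref{lem:wall} applies to $M=M[y]$.
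\end{proof}

\subsection{Descent to the children}
Suppose that $m>1$, and let $r_0=d/e$ be the slope of the node.

\begin{lem}\label{lem:support}
If $r>r_0$, then $X(M,r)$ is empty. If $r<r_0$, then $\cF(M,r)$ is supported on $\cN$.
\end{lem}
\begin{proof}
Let $L$ be a geometric point of $X(M,r)$. If $r>r_0$, then $zL_s\subset L_{s+e(r-r_0)}$, so $z$ is topologically nilpotent. This is impossible, since $I_c\ne\emptyset$ for some $c\ne0$.

Suppose that $r<r_0$. Since $z$ is integral, there is a constant $C$ with $z^jL_s\subset L_{s-C}$ for all $s$ and all $j\ge0$. So $v^{ej}L_s\subset L_{s+ejr_0-C}$, and for large $j$ this lies in $L_{(s+ejr)+}$. Hence $\bar v$ is nilpotent.
\end{proof}

\begin{lem}\label{lem:descent}
The system $\cF(M,r_0)$ is supported on $\chi^{-1}(w)$ for some $w\in W^m$ that is nonzero modulo $p$. If Proposition \ref{prop:acyclic} holds for the children of the node, then $\cF(M,r_0)$ is acyclic.
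\end{lem}
\begin{proof}
We use a subscript $c$ for the objects attached to the child $I_c$. Put $q_0\coloneqq r_0$, and $q_c\coloneqq0$ for $c\ne0$. Then $q_c$ is admissible for that child. First assume that the node is linear.

Let $L$ be an $R$-point of $X(M,r_0)$. Then $z$ preserves each $L_s$. The operator $z-[c]$ is topologically nilpotent on $\bbV_{I_c}$, and the differences of the $[c]$ are units in $W$. So the projections onto the $\bbV_{I_c}$ are $t$-adic limits of polynomials in $z$ over $W$. Hence $L_s=\bigoplus_cL_{c,s}$, with $L_{c,s}$ a lattice in $\bbV_{I_c}(R)$. The summand for $c=0$ satisfies \eqref{eq:uv} for the child $(I_0,u,v)$ at depth $q_0$.

Let $c\ne0$. On $\bbV_{I_c}$ the operator $z^{-1}$ is also a limit of polynomials in $z$. So every lattice preserved by $z$ is mapped onto itself. Thus $v^eL_{c,s}=u^dL_{c,s}=L_{c,s+d}$. The inclusions
\[v^eL_{c,s}\subset v^{e-1}L_{c,s+d/e}\subset L_{c,s+d}\]
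are therefore equalities, and $vL_{c,s}=L_{c,s+d/e}$. By \eqref{eq:down} we get
\begin{equation}\label{eq:child}
u'L_{c,s}=L_{c,s+1/e},\qquad v'L_{c,s}\subset L_{c,s}.
\end{equation}
Conversely \eqref{eq:child} implies \eqref{eq:uv} for $r=r_0$, by \eqref{eq:up}. After multiplying the index $s$ by $e$, the conditions \eqref{eq:child} are the conditions \eqref{eq:uv} for the child $(I_c,u',v')$ at depth $0$. We have shown that
\begin{equation}\label{eq:product}
X(M,r_0)\cong\coprod_{(M^{(c)})}\prod_cX_c(M^{(c)},q_c).
\end{equation}
The union is over the finitely many tuples of types whose graded ranks add up to those of $M$, once the rescaling is undone.

The same decomposition applies to graded spaces. Let $w$ be the vector of coefficients of
\[\prod_c(T-[c])^{m_c},\qquad m_c\coloneqq\sum_{i\in I_c}\ord_i(u).\]
It is nonzero modulo $p$. Consider a graded space with an endomorphism $\xi$ of degree $r_0$ such that $\chi(\xi)=w$. It is the direct sum of the generalized eigenspaces of $\xi^eu^{-d}$. On the summand for $c=0$ the endomorphism $\xi$ is nilpotent. On the summand for $c\ne0$ it is invertible. There \eqref{eq:down} and \eqref{eq:up} exchange the pair $(u,\xi)$ with a pair consisting of an automorphism of degree $1/e$ and a commuting nilpotent endomorphism of degree $0$. So we have an isomorphism of the underlying reduced stacks
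\begin{equation}\label{eq:product-graded}
[\chi^{-1}(w)/\sG_M]\cong\coprod_{(M^{(c)})}\prod_c[\cN_c/\sG_{M^{(c)}}],
\end{equation}
where $\cN_c$ is the nilpotent cone of $\sV_{M^{(c)},q_c}$.

The map $L\mapsto(\gr L,\bar v)$ sends $X_c(M^{(c)},q_c)$ to $[\cN_c/\sG_{M^{(c)}}]$, because $z-[c]$ is topologically nilpotent on $\bbV_{I_c}$. By construction it takes \eqref{eq:product} to \eqref{eq:product-graded}. Hence $\cF(M,r_0)$ is supported on $\chi^{-1}(w)$. On each piece of \eqref{eq:product-graded} it is the external product of the systems $\cF_c(M^{(c)},q_c)$. If these are acyclic, so is $\cF(M,r_0)$.

Now assume that the node is self-dual. Then $z^*=\pm z$. If $z^*=z$, the decompositions above are orthogonal and all children are self-dual. If $z^*=-z$, the child with $c=0$ is self-dual, and for $c\ne0$ the summands for $c$ and $-c$ are isotropic and dual to each other. In that case the data on the summand for $-c$ are determined by the data on the summand for $c$, on which duality imposes no condition. So \eqref{eq:product} and \eqref{eq:product-graded} hold with one factor for each $\sigma$-orbit of children, and we conclude as before.
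\end{proof}

\subsection{End of the proof}\label{subsec:end}
\begin{proof}[Proof of Proposition \ref{prop:acyclic}]
First consider a leaf, so that $u=\pi_i$. By Proposition \ref{prop:lift}(2), on each geometric fiber the $u$-stable lattices are the specializations of the $\pi_i^jW[[\pi_i]]$. By \eqref{eq:orders} and Proposition \ref{prop:lift}(3), the remaining conditions are the same on both fibers. So $X(M,r)$ is, up to universal homeomorphism, a disjoint union of copies of $S$. The group $\sG_M$ is $\bbG_m$ or $\{\pm1\}$, and it acts trivially on $\sV_{M,r}$. Each copy of $S$ therefore contributes a constant complex on a section of $\sV_{M,r}$. Hence $\cF(M,r)$ is acyclic.

Now consider a node of rank $m>1$. By Lemma \ref{lem:finite} we may assume the proposition for its children. By Lemmas \ref{lem:support} and \ref{lem:descent}, it holds for this node at all depths $\ge r_0$. We proceed by descending induction on $r\in\Gamma$, starting at $r_0$. Suppose that it holds at depth $r\le r_0$ for all types, and that $r_1\coloneqq r-1/m!$ is admissible.

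Let $r_1<r'<r$. By Lemma \ref{lem:facet}, each $\cF(M',r')$ is a shift of some $\Res_{\mu,\rho}\cF(M,r)$ with $\rho<0$. The system $\cF(M,r)$ is acyclic. It is supported on $\cN$ if $r<r_0$, and on $\chi^{-1}(w)$ if $r=r_0$. So $\cF(M',r')$ is acyclic by Proposition \ref{prop:criterion}(2).

Finally, each $\cF(M,r_1)$ is supported on $\cN$. By Lemma \ref{lem:wall}, $\Res_{\la,2}\cF(M,r_1)$ is a shift of $\cF(M(\delta\la),r_1+2\delta)$, which we have just shown to be acyclic. So $\cF(M,r_1)$ is acyclic by Proposition \ref{prop:criterion}(1). This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We work at the root, where $u=t$ and $v=\tilde\ga$. Let $r'<r$ be sufficiently close to $r$. By left-continuity $\wt X(M,r')=\wt X(M,r)$, and we have $\sV_{M,r'}=0$. So Proposition \ref{prop:acyclic} at depth $r'$ says that $\wt X(M,r)$, with its exhaustion, is acyclic over $S$. By Lemma \ref{lem:torsor} the same holds for
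\[Y\coloneqq\wt X(M,r)/\sG_M^\circ.\]
This is an increasing union of proper $S$-schemes $Y_j$. Acyclicity means that the specialization maps between the cohomology of the special and geometric generic fibers of the $Y_j$ form an isomorphism of pro-modules in each degree. So specialization induces isomorphisms on homology and on cohomology rings. They commute with all automorphisms of the family.

The space $Y$ is defined over the whole base, and by \S\ref{subsec:ASF} its fibers are affine Springer fibers. In family (II) the two geometric fibers are $\Fl_{M,\ga_k,r}$ and $\Fl_{M,\ga_\bbC,r}$, which gives the second isomorphism. If $F$ has characteristic $p$, then $\ga=\ga_k$. Otherwise we use family (I). Its fibers at $a=1$ and $a=0$ are $\Fl_{M,\ga,r}$ and $\Fl_{M,\ga_k,r}$. Comparing both with the geometric generic fiber gives the first isomorphism. The proof of Proposition \ref{prop:acyclic} did not use that the field in family (I) is the one from which $\tilde\ga$ was constructed. This gives the last assertion.
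\end{proof}

\subsection{Consequences and examples}
\begin{cor}\label{cor:purity}
Keep the assumptions of Theorem \ref{thm:main}.
\begin{enumerate}
\item For all $\ell\ne p$ we have $H_*(\Fl_{M,\ga,r},\bbZ_\ell)\cong H_*(\Fl_{M,\ga_\bbC,r}(\bbC),\bbZ)\otimes\bbZ_\ell$. In particular the Betti numbers of $\Fl_{M,\ga,r}$ are independent of $\ell$.
\item The isomorphism $H_*(\Fl_{M,\ga,r},\bbQ_\ell)\cong H_*(\Fl_{M,\ga_k,r},\bbQ_\ell)$ identifies the weight filtrations. In particular $\Fl_{M,\ga,r}$ is pure if and only if $\Fl_{M,\ga_k,r}$ is pure.
\end{enumerate}
\end{cor}
\begin{proof}
Part (1) follows from the comparison of \'etale and singular cohomology.

For (2), consider the family $Y=\bigcup Y_j$ over the perfection of $\bbA^1_k$, with geometric generic point $\bar\eta$. Each $Y_j$ is defined over a finite field. Let $\cL_j$ be the image of $H_i(Y_{j,\bar\eta},\bbQ_\ell)$ in $H_i(Y_{\bar\eta},\bbQ_\ell)$. It is the stalk of a mixed lisse sheaf on an open subset of $\bbA^1$ over some finite field. For $a=0,1$, the specialization isomorphism $H_i(Y_{\bar\eta},\bbQ_\ell)\to H_i(Y_a,\bbQ_\ell)$ is invariant under inertia. So this sheaf extends to a lisse sheaf at $0$ and $1$, and its stalk at $a$ embeds in $H_i(Y_a,\bbQ_\ell)$ compatibly with a power of Frobenius. By \cite[3.4.1(ii) and 1.8.10]{Del}, it has a filtration by lisse subsheaves that induces the weight filtration on every stalk. Taking the union over $j$ proves the claim.
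\end{proof}

\begin{exa}\label{exa:dyadic}
Let $p=2$, $F=W[1/2]$, $\varpi=2$ and $G=\GL_4$. Put $\pi=2^{1/4}$ and $\ga=\pi^6+\pi^7$. The root has slope $3/2$, and its child has $u'=\ga/2=\pi^2(1+\pi)$ and $v'=\pi^2(1+\pi^3)$. This node has slope $1$. Its child has $v''=\pi^2-\pi$ and slope $1/2$, and the next node is a leaf. The lift satisfies
\[\tilde\ga^2-t^3-t^2\tilde\ga=t^2\tilde\ga\,\tilde v'',\]
which has order $15$. So $\ga_\bbC$ defines a plane branch with semigroup $\langle4,6,15\rangle$, that is, with Puiseux characteristic $(4;6,9)$. The naive analogue $t^{6/4}+t^{7/4}$ of $\ga$ has characteristic $(4;6,7)$ instead. The Jacobi factor of a complex branch with characteristic $(4;6,9)$ has an affine paving \cite{Pio}. Hence the fiber of $\ga$ in the Witt-vector affine Grassmannian has torsion-free homology, concentrated in even degrees.
\end{exa}

\begin{rem}\label{rem:even}
A regular semisimple element has squarefree characteristic polynomial, unless $G$ is an even orthogonal group and $V_0\coloneqq\ker\ga$ has dimension $2$. Theorem \ref{thm:main} and Corollary \ref{cor:purity} hold in this case too. Lift $V_0^\perp$ as in \S\ref{sec:lift}. Lift the quadratic space $V_0$ to the form $xy$ or $x^2-ty^2$ over $W((t))$, with $\tilde\ga=0$ on it. Adjoin this summand to every original node, as a part of the summand with $c=0$. This creates one new terminal node, with $u=t$ and $v=0$. Its self-dual lattice functions are split by the given basis. So its spaces $X(M,r)$ are disjoint unions of copies of $S$, and $f$ maps to the zero section. The systems $\cF(M,r)$ of this node are therefore acyclic, and the rest of the proof is unchanged.
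\end{rem}

\begin{rem}\label{rem:two}
In Theorem \ref{thm:main} a split element $\ga$ gives a split element $\ga_\bbC$. No such comparison exists for $\Sp_4$ over $F=W[1/2]$ with $p=2$. Let $\zeta$ be a primitive cube root of unity and let $\ga=\mathrm{diag}(1,\zeta,-\zeta,-1)$. The two eigenvalues of $\ga^2$ are distinct modulo $2$, so every $\ga$-stable lattice splits along two symplectic planes. The fiber of $\ga$ in the affine Grassmannian is thus a product of two infinite chains of projective lines. It is connected and has dimension $2$.

The fiber of a split integral element $\ga'$ over $\bbC((t))$ has dimension $\sum_{\alpha>0}\val\alpha(\ga')$ by \cite{KL}. If two positive roots have positive valuation on $\ga'$, then all four do. So a fiber of dimension $2$ has only one such root. It is then an affine Springer fiber of a proper Levi subgroup, and it is disconnected.
\end{rem}

\end{document}
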